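# Weyl sums are dense in the plane: ergodicity in every degree, for every irrational leading coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weyl sum cocycle of degree $d\ge2$ is ergodic for every irrational leading coefficient. Consequently, for almost all lower coefficients, the partial Weyl sums are dense in $\mathbb C$. This proves a conjecture of Forrest, answers a question of Fayad, and proves a conjecture of Chen and Shparlinski in all degrees.

## 1. Introduction

Write $e(x)=\exp(2\pi ix)$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. Fix $d\ge2$ and an irrational $\theta$. For $z=(x_0,\dots,x_{d-1})\in\mathbb T^d$ put
$$P_z(k)=\theta k^d+x_{d-1}k^{d-1}+\dots+x_0,\qquad X_k=e(P_z(k)),\qquad S_n=\sum_{k=0}^{n-1}X_k .$$
The polynomial identity $P_{Tz}(k)=P_z(k+1)$ defines a skew translation $T$ of $\mathbb T^d$. It preserves Haar measure $\mu$, and it is ergodic by Weyl's equidistribution theorem. The Weyl sums $S_n$ are the Birkhoff sums of $e(x_0)$. They are generated by the map
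$$F_\theta:\mathbb T^d\times\mathbb C\to\mathbb T^d\times\mathbb C,\qquad F_\theta(z,w)=(Tz,\;w+e(x_0)),$$
which preserves the infinite measure $\mu\otimes\mathrm{Leb}$.

**Theorem A.** *For every $d\ge2$ and every irrational $\theta$, the map $F_\theta$ is conservative and ergodic.*

**Corollary B.** *For every $d\ge2$ and every irrational $\theta$, the sequence*
$$\sum_{k=0}^{n-1}e(\theta k^d+x_{d-1}k^{d-1}+\dots+x_1k),\qquad n\ge1,$$
*is dense in $\mathbb C$ for a full-measure $G_\delta$ set of $(x_1,\dots,x_{d-1})$. Moreover, for almost all $(x_1,\dots,x_{d-1})$ and all bounded Jordan measurable $U,V\subset\mathbb C$ of positive area,*
$$\frac{\#\{n\le N:S_n\in U\}}{\#\{n\le N:S_n\in V\}}\longrightarrow\frac{\operatorname{area}U}{\operatorname{area}V}.$$

Irrationality is necessary in Theorem A, since otherwise $T$ is not ergodic.

### Previous results

To my knowledge, the best earlier results are the following; see the survey in [CS].

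* For $d=2$, Forrest [Fo1] proved density for a residual set of $x_1$ when $\liminf q^{3/2}\|q\theta\|<\infty$. He conjectured that $\liminf q\|q\theta\|=0$ suffices.
* For $d=2$, Forrest [Fo2] proved density for almost every $x_1$ when the partial quotients of $\theta$ satisfy $\sum1/a_n<\infty$ and $\liminf q^{3+\varepsilon}\|q\theta\|=0$ for some $\varepsilon>0$. Fayad [Fa] proved ergodicity under the same hypotheses.
* For $d=2$, Fayad [Fa] and Greschonig, Nerurkar and Volný [GNV] obtained ergodicity for a residual set of $\theta$. Fayad [Fa, §3] asked whether ergodicity, or even topological transitivity, holds for almost every $\theta$, or for all irrational $\theta$.
* For $d\ge3$, Forrest [Fo1] proved density for a residual set of lower coefficients when $\liminf q^d\|q\theta\|<\infty$.
* Chen and Shparlinski [CS] proved that $\liminf|S_n|=0$ on a residual set of coefficient vectors, of Hausdorff dimension at least $6/5$ (their sums start at $k=1$). They conjectured [CS, §4.2] that for each $d\ge2$ the sums are dense for almost all coefficient vectors.

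None of these results covers a set of $\theta$ known to have positive measure. Corollary B proves Forrest's conjecture and, by Fubini, that of Chen and Shparlinski. Theorem A answers Fayad's question. His map is a double cover of ours, and we treat it at the end of §6.

A uniform lower bound $|S_n|\ge c\sqrt n$ for $d=2$ and $\theta$ of bounded type is sometimes attributed to Hardy and Littlewood. It would contradict Corollary B. Fayad [Fa] points out that the attribution is mistaken. The bound is in fact false: if $n$ is even and $x_1=\frac12-(n-1)\theta$, then $X_k=-X_{n-1-k}$, so $S_n=0$.

### Method

The starting point is the work of Griffin and Marklof [GM] on $d=2$. For fixed $\theta$ the laws of $S_N/\sqrt N$ need not converge. They show that these laws move in a compact family, parametrised by the compactified space of unimodular lattices, and that in the cusp the right normalisation is $\sqrt q$ for a denominator $q=o(N)$.

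We use this idea to prove recurrence without a limit theorem. For $d=2$, the normalisation $\sqrt q$ handles $\theta$ of unbounded type, and a reflection argument handles bounded type (§3). For $d\ge3$ no modular parametrisation is available, so we define a compact family of limit laws by its symmetries. A topological argument gives a small-ball bound that is uniform over the family (§4).

To pass from recurrence to ergodicity, we show that the walk $(S_n)_{n<N}$ spreads over a power of $N$ unit squares, in the sense of entropy (§5). A shearing argument shows that a recurrent, non-ergodic Weyl cocycle cannot do this (§6).

## 2. Preliminaries

Expectations refer to $\mu$ unless another law is specified. For an interval $I$ of integers put $S_I=\sum_{k\in I}X_k$. When $d=2$, let $q_k$ be the continued fraction denominators of $\alpha=2\theta$.

**Lemma 1.** *We have $\mathbb E|S_I|^2=|I|$, and the following hold.*

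*(a) If $d\ge3$, then $\mathbb E|S_I|^4\le2|I|^2$, and $\mathbb E|S_I|^2|S_J|^2=|I||J|$ for disjoint $I,J$.*

*(b) If $d=2$ and $q=q_k$, then $\mathbb E|S_q|^4\le8q^2$.*

*(c) Let $d=2$, $q=q_k$, $\rho=q_{k+1}/q_k$, $\omega=\theta q^2+x_1q$ and $G_j=\sum_{0\le i<j}e(i\omega)$. Then for $0\le j<K$ and $0\le r<q$,*
$$\big\|S_{jq+r}-G_jS_q-e(j\omega)S_r\big\|_{L^2}\le2\pi K^{5/2}\sqrt q/\rho .$$

*Proof.* The second moment is Parseval's identity in $x_1$. For (a), integrate in $x_1,x_2$ and note that an unordered pair of integers is determined by its sum and its sum of squares.

For (b), the points $h\alpha$, $0\le h<q$, are $1/(2q)$-separated modulo $1$. Parseval's identity for $|S_q|^2$ gives
$$\mathbb E|S_q|^4\le q^2+2\sum_{h=1}^{q-1}(2\|h\alpha\|)^{-2}\le q^2+4\sum_{i\ge1}(q/i)^2\le8q^2 .$$

For (c), write $q\alpha\equiv\beta \pmod 1$ with $q|\beta|\le1/\rho$. Then
$$X_{iq+l}=X_l\,e(i\omega)\,e\big(\beta(q\tbinom i2+il)\big).$$
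For $0\le i<K$ and $0\le l<q$, the last factor is within $2\pi K^2/\rho$ of $1$. Apply Parseval's identity in $x_1$ to the error, which has at most $Kq$ terms. ∎

Part (c) is an elementary form of the $\sqrt q$ normalisation in [GM, Theorem 5]. A pointwise version appears in [Fo2]. Note that $\omega$ is uniformly distributed modulo $1$.

By the Paley–Zygmund and Chebyshev inequalities,
$$\mathbb E|S_q|^4\le8q^2\quad\Longrightarrow\quad\mu\big(\tfrac12\sqrt q\le|S_q|\le8\sqrt q\big)\ge\tfrac9{128}-\tfrac1{64}>\tfrac1{20}.\tag{1}$$

The cocycle is *recurrent* if, for every $A$ of positive measure and every $\varepsilon>0$, there is $n\ge1$ with $\mu(A\cap T^{-n}A\cap\{|S_n|<\varepsilon\})>0$. In that case almost every $z\in A$ has such a return, as one sees by applying the definition to the exceptional set.

The next lemma is a variant of the recurrence criteria of Conze [Co] and Schmidt [S2]. Put
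$$L_{N,K}(z)=\frac1N\sup_{w\in\mathbb C}\#\{1\le n\le KN:\ |S_n(z)-w|\le\sqrt N\}.$$

**Lemma 2.** *If $\sup_K\limsup_{N\to\infty}\mathbb EL_{N,K}=\infty$, the cocycle is recurrent.*

*Proof.* Suppose it is not. Then there are $A$ of positive measure and $\varepsilon>0$ such that, for almost every $z$, the points $S_m(z)$ with $T^mz\in A$ are $\varepsilon$-separated. Let $M=\lfloor\sqrt N\rfloor$ and $a_M=M^{-1}\sum_{0\le j<M}1_A\circ T^j$. The steps have length one, so for every $w$
$$\sum_{n\ge1:\ |S_n-w|\le\sqrt N}a_M(T^nz)\le\#\{m\ge1:\ T^mz\in A,\ |S_m-w|\le2\sqrt N\}\le C_\varepsilon N .$$
Hence $\mu(A)\,\mathbb EL_{N,K}\le C_\varepsilon+K\|a_M-\mu(A)\|_{L^1}$. The last term tends to $0$ by the ergodic theorem, contradicting the hypothesis. ∎

## 3. Recurrence in degree two

**Proposition 3.** *For $d=2$ the cocycle is recurrent.*

*Proof.* **Case 1: $q_{k+1}/q_k$ is unbounded.** Fix $K$, and take $q=q_k$ with $\rho$ large in terms of $K$. With probability $\frac12$ we have $\|\omega\|\ge\frac14$, and then $|G_j|\le2$. Each of $|S_q|$ and $|S_r|$, for $r<q$, exceeds $4\sqrt q$ with probability at most $\frac1{16}$. The error in Lemma 1(c) exceeds $\sqrt q$ with probability at most $\frac18$. Thus
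$$\mu(|S_n|\le13\sqrt q)\ge\tfrac14\qquad(0\le n<Kq).$$
Taking $N=169q$ gives $\limsup_N\mathbb EL_{N,K}\ge K/676$, and Lemma 2 applies.

**Case 2: $q_{k+1}/q_k$ is bounded.** Then $\alpha$ and $\theta$ are badly approximable. By Hardy and Littlewood [HL], there is $C\ge1$ with $|S_n(z)|\le C\sqrt n$ for all $n$ and $z$. Also there is $B$ such that, for $0<\delta<1$, any $\lceil B/\delta\rceil$ consecutive multiples of $\alpha$ are $\delta$-dense modulo $1$.

We prove the following by induction on $j\ge0$.

> There is an integer $K_j$ such that, for every $N$ and every $z$, some closed disc of radius $(C+1-2^{-j})\sqrt N$ contains $S_n(z)$ for at least $2^jN$ values $n\in[1,K_jN]$.

For $j=0$ take $K_0=1$. Given $K_j$, put
$$L=K_jN,\qquad \delta=\frac{2^{-j-1}}{8\pi CK_j^{3/2}N}.$$
Choose an integer $m\in(L,L+\lceil B/\delta\rceil]$ with $x_1+(2m-1)\theta\equiv\frac12+h\pmod 1$ and $|h|\le\delta$. Since
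$$P_z(m+i)-P_z(m-1-i)=(2i+1)\big(x_1+(2m-1)\theta\big),$$
partial summation gives, for $1\le n\le L$,
$$|S_{m+n}-S_{m-n}|=\Big|\sum_{0\le i<n}X_{m+i}\big(1-e(-(2i+1)h)\big)\Big|\le8\pi CL^{3/2}\delta=2^{-j-1}\sqrt N .$$
Thus the walk nearly retraces itself about time $m$.

The induction hypothesis for $T^mz$ supplies $2^jN$ times $m+n$ with $S_{m+n}$ in one disc. The times $m-n$ double this number, and the radius need only grow by $2^{-j-1}\sqrt N$. All these times lie in $[1,K_{j+1}N]$, with $K_{j+1}$ independent of $N$ and $z$. This completes the induction.

A disc of radius $(C+1)\sqrt N$ is covered by $O_C(1)$ discs of radius $\sqrt N$. So $L_{N,K_j}\gg_C2^j$, and Lemma 2 applies. ∎

## 4. Recurrence in degree at least three

### 4.1. A compact family of laws

Let $\mathcal C$ be the space of continuous $\gamma:[0,\infty)\to\mathbb C$ with $\gamma(0)=0$, under locally uniform convergence. For $w=(u,v)\in\mathbb R^2$ put $\chi_r(w)=e(ur+vr^2)$, and define
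$$\psi^\gamma_{s,t}(w)=\int_s^t\chi_r(w)\,d\gamma(r):=\chi_t(w)\big(\gamma(t)-\gamma(s)\big)-\int_s^t\big(\gamma(r)-\gamma(s)\big)\,\partial_r\chi_r(w)\,dr .\tag{2}$$
This extends to an entire function of $w$. It and its $w$-derivatives are jointly continuous in $(\gamma,s,t,w)$.

Define $M_w\gamma(t)=\psi^\gamma_{0,t}(w)$. Then $\psi^{M_w\gamma}_{s,t}(w')=\psi^\gamma_{s,t}(w+w')$, first for smooth $\gamma$ and then by continuity. So $M$ is a continuous action of $\mathbb R^2$ on $\mathcal C$.

Write $\Delta_I$ for the increment of $\gamma$ over an interval $I$. Let $\mathcal L$ be the set of probability laws on $\mathcal C$ such that:

1. the increments are stationary;
2. the law is invariant under every $M_w$;
3. $\mathbb E|\Delta_I|^2=|I|$, $\ \mathbb E|\Delta_I|^4\le2|I|^2$, and $\mathbb E|\Delta_I|^2|\Delta_J|^2\le|I||J|$ for non-overlapping $I,J$.

By Kolmogorov's criterion $\mathcal L$ is tight. It is closed by Fatou's lemma and the uniform integrability of $|\Delta_I|^2$. Hence $\mathcal L$ is compact. It is also invariant under the scalings $\gamma\mapsto\lambda^{-1/2}\gamma(\lambda\,\cdot)$.

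For $d\ge3$ put
$$\gamma_N(t)=N^{-1/2}\int_0^{Nt}X_{\lfloor r\rfloor}\,dr .$$
By Lemma 1(a) the laws of $\gamma_N$ are tight, and their limit points satisfy condition 3. Condition 1 follows from the $T$-invariance of $\mu$. For condition 2, adding $uk/N+vk^2/N^2$ to $P_z(k)$ preserves $\mu$, because $d\ge3$. It changes $\gamma_N$ into $M_w\gamma_N+O(N^{-1/2})$ on bounded time intervals. So every limit point lies in $\mathcal L$.

### 4.2. Typical paths

Call a time $r>0$ *wild* for $\gamma$ if, for every $\zeta$ with $|\zeta|=1$, there are $r_i\downarrow r$ and $\varepsilon_i\downarrow0$ such that
$$\varepsilon_i^{-1}\psi^\gamma_{r,r_i}\longrightarrow\zeta\chi_r\quad\text{locally uniformly on }\mathbb R^2 .$$

**Lemma 4.** *Under any $\mathbb P\in\mathcal L$, almost every $\gamma$ has these properties:*

*(i) $\gamma$ is not constant on any interval;*

*(ii) the wild times form a residual subset of $(0,\infty)$;*

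*(iii) $M_{(U_i,0)}\gamma\to\gamma$ for some sequence $U_i\to+\infty$.*

*Proof.* (i) Divide an interval $I$ into $n$ equal parts $I_i$. The sum $\sum|\Delta_{I_i}|^2$ has mean $|I|$ and variance at most $|I|^2/n$. So $\gamma$ is constant on $I$ with probability at most $1/n$, for every $n$. Let $I$ range over rational intervals.

(ii) Let $O(\zeta,k)$ be the open set of $r>0$ for which some $r'\in(r,r+1/k)$ and $\varepsilon\in(0,1/k)$ satisfy
$$\max_{|w|\le k}|\varepsilon^{-1}\psi^\gamma_{r,r'}(w)-\zeta\chi_r(w)|<1/k .$$
A time lying in $O(\zeta,k)$ for all roots of unity $\zeta$ and all $k$ is wild. It therefore suffices to show, for each $\zeta$, $k$ and open interval $I$, that the closed set $\mathcal B=\{\gamma:O(\zeta,k)\cap I=\emptyset\}$ is null.

Let $\gamma$ satisfy (i), and let $r\in I$. Let $\varepsilon_i>0$ be the maximum of $|\gamma-\gamma(r)|$ on $[r,r+1/i]$, attained at $r_i$. By (2), along a subsequence, $\varepsilon_i^{-1}\psi^\gamma_{r,r_i}\to\zeta_r\chi_r$ for some $\zeta_r$ of modulus one. For $M_{(u,0)}\gamma$ the corresponding limit is $e(ur)\zeta_r\chi_r$. Hence
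$$M_{(u,0)}\gamma\in\mathcal B\quad\Longrightarrow\quad|e(ur)\zeta_r-\zeta|\ge1/k\ \text{ for all }r\in I .$$
Apply the Kronecker–Weyl theorem to $n$ rationally independent points of $I$. The set of such $u$ has upper density at most $(1-c_k)^n$, where $c_k>0$. Its density is therefore zero. By invariance and dominated convergence,
$$\mathbb P(\mathcal B)=\lim_{U\to\infty}\mathbb E\,\frac1U\int_0^U1_{\mathcal B}(M_{(u,0)}\gamma)\,du=0 .$$

(iii) This is Poincaré recurrence for $M_{(1,0)}$. ∎

### 4.3. Stable zeros

Say that a continuous $\psi:\mathbb R^2\to\mathbb C$ *has a stable zero* if there is a loop in $\mathbb R^2$ on which $\psi$ does not vanish and has nonzero winding number. Every continuous function close enough to $\psi$ on that loop then has a zero in any disc containing the loop.

**Proposition 5.** *If $\gamma$ satisfies (i)–(iii), then $\psi^\gamma_{s,t}$ has a stable zero for some $0<s<t$.*

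*Proof.* Suppose that no $\psi_{s,t}=\psi^\gamma_{s,t}$ has a stable zero. By (i) and Fourier uniqueness, none of them vanishes identically. Let $\mathcal H=\{(s,t):0<s<t\}$, and let $\mathcal G\subset\mathcal H$ be the set of pairs for which $\psi_{s,t}$ has at most countably many zeros in $\mathbb R^2$.

We shall join two distant pairs by a path in $\mathcal G$. The mean rate of rotation of $\psi_{s,t}$ in the variable $u$ will be constant along this path. It will also be close to $s$, which is a contradiction.

**Step 1. The zero set.** Let $\psi=\psi_{s,t}$. A *chart* is an open set with real-analytic coordinates $(x,y)$, ranging over a rectangle centred at $0$, in which
$$\psi=y^ma(x,y),\qquad m\ge1,\quad a\text{ analytic and nowhere zero}.$$
We claim that countably many charts cover all but countably many zeros of $\psi$.

Let $Z_m$ be the set of zeros of order exactly $m$. Its isolated points form a countable set. Let $w\in Z_m$ be a non-isolated point. The real or imaginary part of some derivative of order $m-1$ has nonzero gradient at $w$; take it as the coordinate $y$. Near $w$, the set $Z_m$ lies on the analytic arc $y=0$. By the identity theorem, all derivatives of order less than $m$ vanish on that arc. Thus $\psi=y^ma$ with $a(w)\ne0$, and $w$ lies in a chart. The Lindelöf property gives the claim.

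In particular, $(s,t)\in\mathcal G$ if and only if $\psi_{s,t}$ has no chart.

**Step 2. If an endpoint $r\in\{s,t\}$ is wild, then in every chart $b=a/\chi_r$ has constant argument on the arc $y=0$.**

Let $|\zeta|=1$. By wildness, applied to $\zeta$ or $-\zeta$, moving the endpoint $r$ to suitable $r_i\downarrow r$ changes $\psi$ into
$$\psi^{(i)}=\psi-\varepsilon_i(\zeta+o(1))\chi_r,\tag{3}$$
where $o(1)$ is locally uniform.

Suppose the derivative of $\arg b(x,0)$ is nonzero at some $x_*$. Put $y_*=|b(x_*,0)|^{-1/m}$ and $\zeta=y_*^mb(x_*,0)$. The map $(x,y)\mapsto y^mb(x,0)-\zeta$ has a nondegenerate zero at $(x_*,y_*)$. By (3), near that point it is the uniform limit of
$$(x,y)\mapsto\varepsilon_i^{-1}(\psi^{(i)}/\chi_r)(x,\varepsilon_i^{1/m}y).$$
For large $i$ these maps have winding number $\pm1$ on a small circle. Since $\chi_r$ has winding number zero on every loop, $\psi^{(i)}$ has a stable zero. This contradicts our assumption.

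**Step 3. If $s$ and $t$ are both wild, then $(s,t)\in\mathcal G$.**

Suppose there is a chart. By Step 2, $\chi_t/\chi_s$ is constant on its zero arc. The arc is therefore a segment of a line $u+(s+t)v=u_0$. Use the coordinates $v$ and $y'=u+(s+t)v-u_0$. Near the segment, $y/y'$ is real, analytic and nonzero. We have
$$\psi/\chi_t=\int_s^te\big((u_0+y')(r-t)+v(r-s)(r-t)\big)\,d\gamma(r).$$
Its $m$-th derivative in $y'$ at $y'=0$ is the entire function
$$h(v)=\int_s^t\big(2\pi i(r-t)\big)^m\,e\big(u_0(r-t)+v(r-s)(r-t)\big)\,d\gamma(r).$$
By Step 2, on some real interval $h$ is nonzero and has constant argument. So a nonzero constant multiple of $h$ is real on $\mathbb R$.

Since $(r-s)(r-t)\le0$, integration by parts gives $|h(v)|\ll1+|v|$ for $\operatorname{Im}v\le0$. By reflection this holds on all of $\mathbb C$. Hence $h$ is a polynomial.

For $v=-i\lambda$ with $\lambda>0$, call the integrand $f_\lambda(r)$. Since $f_\lambda(t)=0$,
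$$h(-i\lambda)=-\int_s^t\big(\gamma(r)-\gamma(s)\big)f_\lambda'(r)\,dr,$$
and since $m\ge 1$,
$$|f_\lambda'(r)|\ll\big(1+\lambda(t-r)\big)\exp\big(-2\pi\lambda(r-s)(t-r)\big).$$
As $\lambda\to\infty$, the integral $\int_s^t|f_\lambda'|$ stays bounded, and $\int_{s+\eta}^t|f_\lambda'|\to0$ for each $\eta>0$. Continuity of $\gamma$ at $s$ gives $h(-i\lambda)\to0$. So the polynomial $h$ is zero, a contradiction.

**Step 4. $\mathcal G$ is path-connected.**

Let $\mathcal W_j$ be the set of $(s,t)$ with $1/j\le s\le t-1/j$ and $t\le j$ such that $\psi_{s,t}$ vanishes on a continuum in $[-j,j]^2$ of diameter at least $1/j$. These continua form a compact space in the Hausdorff metric, so $\mathcal W_j$ is compact. By Step 1, $\mathcal H\setminus\mathcal G=\bigcup_j\mathcal W_j$.

We first show that $\mathcal W_j$ contains no segment parallel to an axis. Otherwise, choose an interior point of the segment at which the varying endpoint $r$ is wild, and let $\psi$ be the corresponding function. Take countably many charts as in Step 1. By Step 2 there is a unit $\zeta$ that is not a real multiple of $b(x,0)$ in any of them.

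For large $i$, the function $\psi^{(i)}$ in (3) vanishes on a continuum $C_i\subset[-j,j]^2$ of diameter at least $1/j$. A subsequence of the $C_i$ converges to a nondegenerate continuum of zeros of $\psi$. This limit is uncountable, so it contains a point $w$ of one of the charts. Take $w_i\in C_i$ with $w_i\to w$. Then (3) gives
$$y(w_i)^m\,b(w_i)=\varepsilon_i(\zeta+o(1)).$$
Hence $b(w)\in\mathbb R\zeta$, contrary to the choice of $\zeta$.

Next suppose that $\mathcal W_j$ contains a nondegenerate continuum $\Gamma$. By (ii), the non-wild times are covered by countably many closed nowhere dense sets $Y_l$. By Step 3, $\Gamma$ is covered by the sets $Y_l\times\mathbb R$ and $\mathbb R\times Y_l$. By Baire's theorem, one of them contains a nonempty relatively open subset of $\Gamma$. Every such subset contains a nondegenerate continuum, by the boundary bumping theorem. One projection of that continuum is connected and nowhere dense, hence a point. So the continuum is a segment parallel to an axis, which we have excluded.

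Thus $\mathcal W_j$ is compact and totally disconnected. Such a set is nowhere dense and does not disconnect any open disc [HW, Theorem IV 4]. Fix two points of $\mathcal G$, and consider the Baire space of paths in $\mathcal H$ joining them, with the uniform metric. The paths avoiding $\mathcal W_j$ form an open set. This set is dense: divide a path into pieces lying in small discs, move the division points off $\mathcal W_j$, and rejoin them inside the discs. By Baire's theorem some path avoids every $\mathcal W_j$.

**Step 5. Mean rotation.**

Let $p=(s,t)\in\mathcal G$. The open set $\{\psi_p\ne0\}$ is connected, and $\psi_p$ has winding number zero on each loop in it. So $\psi_p=|\psi_p|\,e(\Theta_p)$ there, with $\Theta_p$ real and continuous. By (iii),
$$\psi_p(w+(U_i,0))\to\psi_p(w)\quad\text{locally uniformly in }(p,w).\tag{4}$$
Choose $w$ with $\psi_p(w)\ne0$, and define, for large $i$,
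$$D_i(p,w)=\Theta_p(w+(U_i,0))-\Theta_p(w),\qquad W(p)=\limsup_{i\to\infty}D_i(p,w)/U_i .$$

The value $W(p)$ does not depend on $w$. Indeed, join $w$ to $w'$ by a zero-free path. By (4), the increment of $\Theta_p$ along its translate by $(U_i,0)$ tends to the increment along the path itself. So $D_i(p,w)-D_i(p,w')\to0$.

Moreover, $W$ is constant along any path in $\mathcal G$. On a short closed piece of the path we can use a single $w$. For large $i$, the function $D_i(p,w)$ is continuous along this piece, because a zero-free path from $w$ to $w+(U_i,0)$ stays zero-free under small changes of $p$. By (4), $D_i(p,w)$ also stays within $\frac14$ of $\mathbb Z$. It therefore varies by at most $\frac12$, and $W$ is constant on the piece.

Finally, we claim that
$$|W(s,t)-s|\le10(t-s).\tag{5}$$
Choose $v$ so that $\psi_p(\cdot,v)$ has no real zero, and put $f(u)=e(-su)\psi_p(u,v)/\psi_p(0,v)$. By (2),
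$$|f(u)|\ll(1+|u|)\exp(2\pi(t-s)|u|)\qquad(u\in\mathbb C).$$
The entire function $f(u)+\overline{f(\bar u)}$ equals $2$ at $0$. By Jensen's formula on the disc of radius $3U$, it has at most $6\pi(t-s)U+O(\log U)$ zeros in $[0,U]$. Between consecutive zeros of $\operatorname{Re}f$, the argument of $f$ changes by at most $\pi$. Hence
$$|D_i(p,(0,v))-sU_i|\le3\pi(t-s)U_i+O(\log U_i),$$
which proves (5).

Now take a pair of wild times in $(0,1)$ and another in $(30,31)$. By Steps 3 and 4 they are joined by a path in $\mathcal G$, so they have the same value of $W$. By (5) this value is at most $11$ and at least $20$. This contradiction proves the proposition. ∎

### 4.4. Small balls and recurrence

**Proposition 6.** *There are $c>0$ and $K>1$ such that, for all $\mathbb P\in\mathcal L$ and $0<\eta\le1$,*
$$\int_{1/K}^K\mathbb P(|\gamma(t)|<\eta)\,dt\ge c\eta^2 .$$

*Proof.* Fix $\mathbb P_0\in\mathcal L$. By Lemma 4 and Proposition 5, there is $\gamma_0$ in its support such that some $\psi^{\gamma_0}_{s,t}$ has a stable zero. So there are an open neighbourhood $\mathcal U$ of $\gamma_0$ and constants $\delta,R>0$, $\Lambda\ge1$ with the following property. For $\gamma\in\mathcal U$ and $t'\in[t,t+\delta]$, the function $\psi^\gamma_{s,t'}$ has a zero in $|w|\le R$ and is $\Lambda$-Lipschitz on $|w|\le R+1$.

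For such $\gamma$ and $t'$, the inequality $|\psi^\gamma_{s,t'}|<\eta$ holds on a proportion at least $\eta^2/(\Lambda(R+1))^2$ of the larger disc. Under any $\mathbb P\in\mathcal L$, the variable $\psi^\gamma_{s,t'}(w)$ has the law of $\gamma(t'-s)$. Averaging over $w$ gives
$$\mathbb P(|\gamma(t'-s)|<\eta)\ge\frac{\mathbb P(\mathcal U)\,\eta^2}{\Lambda^2(R+1)^2}.$$
The set $\{\mathbb P:\mathbb P(\mathcal U)>\frac12\mathbb P_0(\mathcal U)\}$ is an open neighbourhood of $\mathbb P_0$. Integrate over $t'$, and cover the compact set $\mathcal L$ by finitely many such neighbourhoods. ∎

**Proposition 7.** *For $d\ge3$ the cocycle is recurrent.*

*Proof.* Let $\mathbb P\in\mathcal L$ be a limit point of the laws of $\gamma_N$. For $\lambda\ge1$, apply Proposition 6 to the law of $\lambda^{-1/2}\gamma(\lambda\,\cdot)$ with $\eta=\frac12\lambda^{-1/2}$. This gives
$$\int_{\lambda/K}^{\lambda K}\mathbb P(|\gamma(t)|<\tfrac12)\,dt\ge c/4 .$$
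Hence the integral over $(0,\infty)$ diverges. For integers $N\ge4$ and $K'\ge1$,
$$\mathbb EL_{N,K'}\ge\int_0^{K'}\mu(|\gamma_N(t)|<\tfrac12)\,dt .$$
The portmanteau theorem and Fatou's lemma now verify the hypothesis of Lemma 2. ∎

## 5. A lower bound for entropy

From now on $d\ge2$ is arbitrary. We use multiscale entropy in the manner of Hochman and Shmerkin [HS], with averaging over grids as in [V].

For a finitely supported probability measure $\nu$ on $\mathbb C$, let $H_i(\nu)$ be its Shannon entropy with respect to a square grid of side $2^i$, averaged over translates of the grid. For $I=[a,b]$ with integers $0\le a<b$, put $H_I=H_a-H_b$. This is an average of conditional entropies for nested grids. It is therefore nonnegative, concave in $\nu$, and translation invariant. Also $\sum_I H_I\le H_0$ for any disjoint family of intervals.

Suppose $\nu$ is uniform on $K$ points whose mutual distances lie in $[2^{a+1},2^{b-2}]$. Then
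$$H_{[a,b]}(\nu)\ge\tfrac12\log K .\tag{6}$$
Indeed, the fine grid separates all the points, while at least half of the translates of the coarse grid put them in a single square.

For a finite set $F$ of times put $\nu_F=|F|^{-1}\sum_{n\in F}\delta_{S_n(z)}$, and write $\nu_N=\nu_{\{0,\dots,N-1\}}$. If $N$ is even and $F\subset[0,N/2]$, then $\nu_N\ge N^{-1}\sum_{0\le s<N/2}\nu_{s+F}$. Concavity, nonnegativity and stationarity give
$$\mathbb EH_I(\nu_N)\ge\tfrac12\mathbb EH_I(\nu_F).\tag{7}$$

**Proposition 8.** $\displaystyle\limsup_{N\to\infty}\frac{\mathbb EH_0(\nu_N)}{\log N}>0$.

*Proof.* For $d=2$ let $q_k$ be as before. For $d\ge3$ put $q_k=2^k$. In both cases (1) applies to $q=q_k$. Put
$$\rho_k=q_{k+1}/q_k,\qquad R_k=\min(\rho_k,q_k).$$
Fix a large absolute constant $R_*$. Let $K=K_k$ be $2$ if $R_k\le R_*$, and $\lfloor R_k^{1/10}\rfloor$ otherwise.

We claim that, with probability at least $\frac1{40}$, the points $S_{jq}$, $0\le j<K$, have mutual distances in $[K^{-3}\sqrt q,K^3\sqrt q]$. If $R_k\le R_*$, this follows from (1).

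Otherwise $d=2$ and $\rho_k\ge K^{10}$. By the uniformity of $\omega$ and Lemma 1(c), outside a set of measure $O(1/K)$ we have
$$\|j\omega\|\ge K^{-2},\qquad|S_{jq}-G_jS_q|\le K^{-3}\sqrt q\qquad(1\le j<K).$$
The first condition gives $2K^{-2}\le|G_j-G_{j'}|\le K$ for $0\le j'<j<K$. Intersecting with the event in (1) proves the claim, provided $R_*$ is large enough.

Put $c_k=\frac12\log_2q_k$ and
$$I_k=\big[\lfloor c_k-3\log_2K_k-1\rfloor,\ \lceil c_k+3\log_2K_k+2\rceil\big].$$
For all large $k$ we have $I_k\subset[0,\infty)$ and $|I_k|\asymp\log K_k\asymp\log(2R_k)$. By (6) and (7),
$$\mathbb EH_{I_k}(\nu_N)\gg|I_k|\qquad\text{for even }N\ge2(K_k-1)q_k .\tag{8}$$

If $\rho_k\ge q_k$ infinitely often, take $N=2q_k^2$ for those $k$. Then $|I_k|\gg\log N$, and we are done.

Otherwise $|I_k|\gg c_{k+1}-c_k$ for all $k\ge k_0$, with $k_0$ large. A concentric dilate of $I_k$ by a fixed factor then contains $[c_k,c_{k+1}]$. Apply Vitali's covering lemma to these dilates for $k_0\le k\le l$. It yields disjoint intervals $I_k$ of total length $\gg c_{l+1}-c_{k_0}$. Sum (8) over them with $N=2q_{l+1}$, and let $l\to\infty$. ∎

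## 6. From recurrence to ergodicity

Extend $S_n$ to $n\in\mathbb Z$ by the cocycle identity. A number $a\in\mathbb C$ is an *essential value* if, for every $A$ of positive measure and every $\varepsilon>0$, there is $n\in\mathbb Z$ with
$$\mu(A\cap T^{-n}A\cap\{|S_n-a|<\varepsilon\})>0 .$$
By Schmidt [S1], the essential values form a closed subgroup $\mathcal E\subset\mathbb C$, and $F_\theta$ is ergodic if and only if $\mathcal E=\mathbb C$.

Translating $x_0$ commutes with $T$ and rotates all the $S_n$. Hence $\mathcal E$ is rotation invariant, so it is $\{0\}$ or $\mathbb C$. This observation is from [GNV]; see also [Fa].

**Proposition 9.** *If the cocycle is recurrent and $\mathcal E=\{0\}$, then $\mathbb EH_0(\nu_N)=o(\log N)$.*

*Proof.* Fix $\delta\in(0,\frac14)$ and an integer $m\ge1/\delta$. Put
$$\kappa=\frac{\delta}{2m},\qquad J=\lceil1/\kappa\rceil\ge2m,\qquad\sigma=\frac1{9J^2}.$$
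Implied constants may depend on these parameters and on the sets chosen below, but not on $n$, $N$ or $z$.

**Step 1. Sets whose returns avoid an annulus.** Up to a null set, $\mathbb T^d$ is a countable union of sets $B$ such that
$$z,\,T^nz\in B\quad\Longrightarrow\quad|S_n(z)|\notin[1,3].\tag{9}$$
We recall the standard argument. For $a\ne0$ there are $\eta>0$ and a set $B_a$ of positive measure whose returns satisfy $|S_n-a|\ge2\eta$. Consider the sets $\{z:T^kz\in B_a,\ S_k(z)\in Q\}$, where $k\ge0$ and $Q$ runs through a grid of squares of diameter less than $\eta$. By ergodicity they cover almost every point. Since
$$S_n(T^kz)=S_n(z)+S_k(T^nz)-S_k(z),$$
their returns satisfy $|S_n-a|\ge\eta$. Cover the annulus by finitely many discs $\{|w-a|<\eta\}$ and take the common refinement of the corresponding covers.

Write $z[h,y]$ for the point obtained by adding $hk+y$ to $P_z(k)$. Then
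$$T^n(z[h,y])=(T^nz)[h,y+nh],\qquad|S_n(z[h,y])|=\Big|\sum_{0\le k<n}X_k(z)e(kh)\Big|.\tag{10}$$
Given $B$ as in (9) and $r_0>0$, let $A$ be the set of $z\in B$ such that, for all $0<r,r'\le r_0$,
$$\operatorname{area}\{(h,y)\in[0,r]\times[0,r']:\ z[h,y]\notin B\}\le\tfrac14\sigma rr' .\tag{11}$$
Saks's strong density theorem [Sa, Ch. IV, §10] says that almost every point of a measurable planar set is a density point with respect to axis-parallel rectangles of arbitrary eccentricity. By Fubini, the sets $A$ exhaust almost all of $B$ as $r_0\to0$. So countably many such sets $A$ cover almost all of $\mathbb T^d$. Fix one of them.

**Step 2. Close returns force weighted sums to be small.** We claim that if $n$ is large, $z,T^nz\in A$ and $|S_n(z)|<1$, then
$$\Big|\sum_{0\le k<n}p(k)X_k(z)\Big|\ll n^\delta\max_{[0,n]}|p|\qquad\text{for all polynomials }p\text{ of degree}\le2m .\tag{12}$$
The proof uses polynomial divergence, in the spirit of Ratner [R].

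Put $f(h)=\sum_{0\le k<n}X_k(z)e(kh)$, and let $f_J$ be its Taylor polynomial of degree $J$ at $0$. On $[0,n^{-1-\kappa}]$, for large $n$,
$$|f-f_J|\le n(2\pi n^{-\kappa})^{J+1}\le\tfrac14 .$$
Suppose $|f|$ reaches $2$ in this interval, for the first time at $r$. Then $|f_J|\le\frac94$ on $[0,r]$, and Markov's polynomial inequality gives $|f_J'|\le9J^2/(2r)$ there. It follows that $1\le|f|\le2$ on $[(1-\sigma)r,r]$.

Consider the rectangle of points $(h,y)\in[(1-\sigma)r,r]\times[0,nr]$, of area $\sigma nr^2$. For large $n$ we have $2nr\le r_0$. By (11) at $z$, the points with $z[h,y]\notin B$ have area at most $\frac14\sigma nr^2$. The shear in (10) preserves area and maps the rectangle into $[0,r]\times[0,2nr]$. By (11) at $T^nz$, the points with $T^n(z[h,y])\notin B$ have area at most $\frac12\sigma nr^2$. Any remaining point contradicts (9).

Thus $|f_J|\le\frac94$ on all of $[0,n^{-1-\kappa}]$. The coefficients of $\xi\mapsto f_J(n^{-1-\kappa}\xi)$ are then $O_J(1)$. For $0\le j\le2m$ this says
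$$\Big|\sum_{0\le k<n}(k/n)^jX_k\Big|\ll n^{j\kappa}\le n^\delta,$$
which proves (12).

**Step 3. Long first returns are rare.** For $z\in A$ define
$$\tau(z)=\min\{n\ge1:\ T^nz\in A,\ |S_n(z)|<1\}.$$
By recurrence, $\tau$ is finite almost everywhere on $A$.

Fix $z\in\mathbb T^d$ and a large $N$. We count the pairs $(s,t)$ with
$$0\le s<N,\qquad T^sz\in A,\qquad t-s=\tau(T^sz)\in[N,2N).$$
Since $\tau(T^sz)\ge N$, distinct pairs satisfy $|S_s-S_{s'}|\ge1$.

Cover $[0,3N]^2$ by $O(N^{2\delta})$ squares of side $N^{1-\delta}$, and let $(s,t)$, $(s',t')$ be pairs in the same square. By Hermite interpolation there is a fixed polynomial $p_0$ of degree less than $2m$ such that $p_0-1$ vanishes to order $m$ at $0$ and $p_0$ vanishes to order $m$ at $1$. Put $p(k)=p_0((k-s)/(t-s))$.

Then $p=O(1)$ on $[0,3N]$. Between $s$ and $s'$ we have $p=1+O(N^{-m\delta})$, and between $t$ and $t'$ we have $p=O(N^{-m\delta})$. Since $m\delta\ge1$,
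$$\sum_{s\le k<t}p(k)X_k-\sum_{s'\le k<t'}p(k)X_k=S_{s'}-S_s+O(1).$$
Both sums on the left are $O(N^\delta)$, by (12) applied to $T^sz$ and $T^{s'}z$.

So the points $S_s$ arising from one square are $1$-separated and lie in a disc of radius $O(N^\delta)$. Each square therefore contains $O(N^{2\delta})$ pairs, and there are $O(N^{4\delta})$ pairs in all. Integrating over $z$ gives
$$N\,\mu\{z\in A:N\le\tau<2N\}\ll N^{4\delta}.$$
Since $\tau$ is finite almost everywhere, dyadic summation yields
$$\mu\{z\in A:\tau\ge N\}\ll N^{4\delta-1}\qquad(N\ge1).\tag{13}$$

**Step 4. Few squares are visited.** On the set of times $\{s:T^sz\in A\}$, the relation $|S_s-S_t|<1$ is an equivalence relation, by (9). Let $R_A(z,N)$ be the number of classes meeting $[0,N)$. The last element $s$ of such a class in $[0,N)$ satisfies $\tau(T^sz)\ge N-s$. By (13),
$$\mathbb ER_A(\cdot,N)\le\sum_{n=1}^N\mu\{z\in A:\tau\ge n\}\ll N^{4\delta}.$$
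The points $S_s$ belonging to one class meet at most four squares of any unit grid.

Choose finitely many of the sets $A$ whose union has measure greater than $1-\delta$. Let $R(z,N)$ be the sum of their counts $R_A$. Let $b(z,N)$ be the proportion of $n\in[0,N)$ for which $T^nz$ lies outside their union, so that $\mathbb Eb<\delta$. Splitting $\nu_N$ according to these two kinds of times gives
$$H_0(\nu_N)\le\log2+\log(1+4R)+b\log N .$$
By Jensen's inequality, $\mathbb EH_0(\nu_N)\le5\delta\log N+O(1)$. Since $\delta$ was arbitrary, the proposition follows. ∎

**Proof of Theorem A.** The cocycle is recurrent by Propositions 3 and 7. Propositions 8 and 9 then exclude $\mathcal E=\{0\}$. Hence $\mathcal E=\mathbb C$ and $F_\theta$ is ergodic. An ergodic invertible measure-preserving map of a non-atomic space is conservative. ∎

**Proof of Corollary B.** By Hopf's ratio ergodic theorem, for almost every $(z,w)$ the sequence $w+S_n(z)$ has the stated ratio limits for all rational rectangles. By approximation it has them for all bounded Jordan measurable sets of positive area. This last property is unchanged when the sequence is translated or rotated, so it does not depend on $w$ or $x_0$. It implies density. Finally, density is a $G_\delta$ condition on the coefficients, because each $S_n$ is continuous. ∎

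**Fayad's map.** The map in [Fa] is
$$f_\theta(x,y,w)=(x+\theta,\ y+2x+\theta,\ w+e(y)).$$
It is a two-to-one extension of $F_\theta$ for $d=2$, through $x_1=2x$, $x_0=y$. By Theorem A, each invariant set meets almost every fibre in the same number of points. The invariant $\sigma$-algebra therefore consists, modulo null sets, of at most two atoms.

Translations in $w$ permute these atoms, and they do so trivially because $\mathbb C$ is divisible. Each atom thus has the form $A\times\mathbb C$, with $A$ invariant under the ergodic base map. So $f_\theta$ is ergodic for every irrational $\theta$.
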